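\documentclass{amsart}
\usepackage[scale=0.75,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\h}{\mathfrak h}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\uv}{\underline v}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\re}{Re}
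\DeclareMathOperator{\im}{Im}

\title[Scattering for NLKG on $\R^d\times\T$ in the full range]{Large data scattering for the defocusing NLKG on $\R^d\times\T$: all dimensions and both critical powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finite energy solution of the defocusing Klein-Gordon equation with nonlinearity $|u|^\alpha u$ on the waveguide $\R^d\times\T$ scatters, for all $d\geq1$ and all $\frac4d\leq\alpha\leq\frac4{d-1}$, with space-time bounds depending only on the energy. This removes the restriction $d\leq4$ from a theorem of Forcella and Hari and adds the mass-critical and the energy-critical endpoints. The mass-critical case rests on a scattering theorem, proved here in every dimension, for a resonant Schr\"odinger system with infinitely many different masses.
\end{abstract}
\maketitle

\section{Introduction}

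Let $d\geq1$ and $\T=\R/2\pi\mathbb Z$. This paper concerns the long-time behavior of the real-valued solutions to
\begin{equation}\label{NLKG}
\left\{\begin{aligned}
\partial_{tt}u-\Delta_{x,y}u+u&=-|u|^\alpha u,\qquad (t,x,y)\in\R\times\R^d\times\T,\\
(u,\partial_tu)(0)&\in H^1(\R^d\times\T)\times L^2(\R^d\times\T).
\end{aligned}\right.
\end{equation}
The power lies in the closed interval between the mass-critical exponent of $\R^d$ and the energy-critical exponent of $\R^{d+1}$:
\begin{equation}\label{range}
\frac4d\leq\alpha\leq\frac4{d-1}\quad\text{if }d\geq2,\qquad\qquad 4\leq\alpha<\infty\quad\text{if }d=1.
\end{equation}

On euclidean space, energy scattering is known in the whole corresponding range. The intercritical powers are due to Brenner \cite{Br} and Ginibre and Velo \cite{GV2}, and to Nakanishi \cite{Nak1} in dimensions one and two. The energy-critical power is due to Nakanishi \cite{Nak2}. The mass-critical power was treated by Killip, Stovall and Visan \cite{KSV} for $d=2$, by Ikeda, Inui and Okamoto \cite{IIO} for $d=1$, and by Cheng, Guo and Masaki \cite{CGM} for $d\geq3$. These three works use the scattering theorem for the mass-critical Schr\"odinger equation (NLS), proved by Dodson \cite{D3,D1,D2}.

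On product spaces, NLS has been studied by many authors, see for instance \cite{TV,HP,CGYZ}. Less is known for the Klein-Gordon equation (NLKG). Hari and Visciglia \cite{HV} proved scattering for small data in total dimension at most six, critical powers included. Forcella and Hari \cite{FH} proved it for large data when $1\leq d\leq4$ and $\frac4d<\alpha<\frac4{d-1}$, and left the critical cases open. To our knowledge, theirs is the best large data result for \eqref{NLKG}. We prove scattering in the whole range \eqref{range}. Set
\[
p=2+\frac4d,\qquad r=\frac{\alpha(d+2)}2\geq p.
\]

\begin{theorem}\label{main}
Let $d\geq1$ and assume \eqref{range}. Then \eqref{NLKG} has a unique global solution $u\in\mathcal C(\R;H^1)\cap\mathcal C^1(\R;L^2)\cap L^r_{loc}(\R;L^r)$. If its energy is at most $E$, then
\[
\|u\|_{L^p(\R\times\R^d\times\T)}+\|u\|_{L^r(\R\times\R^d\times\T)}\leq C(E).
\]
Moreover, there are finite energy solutions $u^\pm$ to $\partial_{tt}u^\pm-\Delta_{x,y}u^\pm+u^\pm=0$ such that
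\[
\lim_{t\to\pm\infty}\|u(t)-u^\pm(t)\|_{H^1}+\|\partial_tu(t)-\partial_tu^\pm(t)\|_{L^2}=0.
\]
\end{theorem}

The hardest case is $\alpha=\frac4d$, where solutions that are very spread out in $x$ remain nonlinear. Let $F(u)=|u|^\alpha u$ and $A=\sqrt{1-\partial_y^2}$. Such solutions are described by the \emph{resonant system}
\begin{equation}\label{RS}
i\partial_tv+\tfrac12A^{-1}\Delta_xv=A^{-1}\cN(v),\qquad
\cN(v)=\lim_{T\to\infty}\frac1T\int_0^Te^{i\tau A}F(\re e^{-i\tau A}v)\,d\tau .
\end{equation}
The $j$-th Fourier mode in $y$ solves a Schr\"odinger equation with mass $\sqrt{1+j^2}$.

\begin{theorem}\label{mainRS}
Let $d\geq1$ and $\alpha=\frac4d$. For every datum in $\cE=L^2(\R^d;H^1(\T))$, the solution to \eqref{RS} is global and satisfies $\|v\|_{L^p(\R\times\R^d;L^2(\T))}\leq C(\|v(0)\|_\cE)$.
\end{theorem}

\begin{remark}
For data independent of $y$, Theorem \ref{mainRS} is Dodson's theorem, which we do not use. Related results are known for the cubic resonant system of NLS on $\R^2\times\T$, whose modes all have the same mass \cite{YZ}, and for some finite systems \cite{IKN,Wang}. They do not cover \eqref{RS}. We say nothing about the focusing equation, about $\alpha<\frac4d$, or about two-dimensional compact factors. Circles of other lengths are discussed in Remark \ref{periods}.
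\end{remark}

We follow the concentration-compactness and rigidity method of Kenig and Merle \cite{KM}, and we treat large-scale profiles in the spirit of \cite{KSV,HP}. The plan for Theorem \ref{mainRS} is Dodson's: a long-time estimate for high frequencies, followed by a frequency-localized Morawetz estimate with a regularized scale function \cite{D3,Dfoc}. The unbounded masses require two changes. First, the long-time estimate is proved mode by mode, by a positive commutator argument. This argument is modelled on the bilinear virial identities of Planchon and Vega \cite{PV}, and it uses translation-invariant bilinear norms as in Ifrim and Tataru \cite{IT}. Second, we replace the interaction Morawetz estimate by a one-particle estimate, centered on a curve chosen so that the inertial force has a good sign. The last step, a gain of regularity for self-similar solutions, follows an idea of Killip, Tao and Visan \cite{KTV}.

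\subsection{Outline of the paper}
Section \ref{sec:str} contains the Strichartz estimates and reduces Theorem \ref{main} to a bound in $L^p$. The energy-critical power is dealt with there. In Section \ref{sec:prof} we introduce profiles and relate \eqref{NLKG} to \eqref{RS}. In Section \ref{sec:crit} we construct a critical element for each equation, assuming that the corresponding theorem fails. Both are excluded in Section \ref{sec:rig}. The Appendix describes the resonances.

\subsection{Notations}
We write $\omega=\sqrt{1-\Delta_{x,y}}$ and $s=\frac12-\frac1p=\frac1{d+2}$. The spaces $W^{\kappa,q}$ are Bessel potential spaces. We identify a solution $u$ with $\psi=u+i\omega^{-1}\partial_tu$. Thus $u=\re\psi$, and $\psi$ solves
\begin{equation}\label{lin}
i\partial_t\psi-\omega\psi=\omega^{-1}G
\end{equation}
with $G=F(u)$. The energy is $E(u)=\frac12\|\omega\psi\|_{L^2}^2+\frac1{\alpha+2}\|u\|_{L^{\alpha+2}}^{\alpha+2}$.

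Solutions to \eqref{RS} are functions of $(t,x)$ with values in $\h=L^2(\T;\mathbb C)$. For such functions, $|v|$ is the norm of $\h$, $\langle\cdot,\cdot\rangle$ is its scalar product (linear in the first argument), $L^q$ means $L^q(\,\cdot\,;\h)$, and $\nabla,\Delta$ act on $x$. The letter $m$ denotes an eigenvalue of $A$, and $v_m$ is the component of $v$ in its eigenspace, whose dimension is at most two. For both equations, $S_I$ is the space-time $L^p$ norm on the time interval $I$.

The operator $P_{\leq L}$ has symbol $\chi(\zeta/L)$, where $\zeta$ is dual to $x$ and $\chi$ is smooth, radial, nonincreasing, equal to $1$ for $|\zeta|\leq1$ and to $0$ for $|\zeta|\geq2$. Its kernel is $k_L$, and $P_{>L}=1-P_{\leq L}$. We pass to subsequences without saying so.

\section{Strichartz estimates}\label{sec:str}

The proof in \cite{FH} puts the nonlinearity in $L^1L^2$, which forces $d\leq4$. We use $L^{p'}$ instead.

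\begin{prop}\label{str}
For $t\neq0$,
\begin{equation}\label{decay}
\|\omega^{-1}e^{it\omega}G\|_{L^p_xH^s_y}\lesssim|t|^{-2/p}\|G\|_{L^{p'}_xH^{-s}_y}.
\end{equation}
If $\psi$ solves \eqref{lin} and $p\leq q\leq\infty$, then
\begin{align}
\|\psi\|_{L^\infty H^{1/2}}+\|\psi\|_{L^p_{t,x}H^s_y}&\lesssim\|\psi(0)\|_{H^{1/2}}+\|G\|_{L^{p'}_{t,x}H^{-s}_y},\label{str0}\\
\|\psi\|_{L^\infty H^1}+\|\psi\|_{L^qW^{s+1/q,p}}&\lesssim\|\psi(0)\|_{H^1}+\|G\|_{L^{p'}W^{1/2,p'}}.\label{str1}
\end{align}
\end{prop}

Since $H^s(\T)\subset L^p(\T)$, we may replace $H^s_y$ and $H^{-s}_y$ by $L^p_y$ and $L^{p'}_y$.

\begin{proof}
On $\R^d$, at dyadic frequency $\Lambda\geq1$, the operator $e^{it\langle\nabla\rangle}$ maps $L^1$ to $L^\infty$ with norm $O(\Lambda^{(d+2)/2}|t|^{-d/2})$, see \cite{Br,GV2}. By interpolation and Littlewood-Paley theory, $\langle\nabla\rangle^{-1}e^{it\langle\nabla\rangle}$ maps $L^{p'}$ to $L^p$ with norm $O(|t|^{-2/p})$. As in \cite{HV}, we rescale to change the mass to $m$, which multiplies this norm by $m^{-2s}$. Summing squares over the modes with Minkowski's inequality gives \eqref{decay}. The Hardy-Littlewood-Sobolev inequality and the $TT^*$ argument give \eqref{str0}. Applying it to $\omega^{1/2}\psi$ gives \eqref{str1} for $q=p$. The case $q=\infty$ is the embedding $H^1\subset W^{s,p}$, and we interpolate.
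\end{proof}

Let $\sigma=(d+1)(\frac1p-\frac1r)$ and $Y(I)=L^r(I;W^{\sigma,p})$, so that $Y(I)\subset L^r(I;L^r)$. The condition $\alpha\leq\frac4{d-1}$ is equivalent to $\sigma\leq s+\frac1r$. Hence \eqref{str1} controls the $Y$ norm. As $\frac1{p'}=\frac1p+\frac\alpha r$, H\"older's inequality and the fractional chain rule \cite{CW} give, for $0\leq\kappa\leq\frac12$,
\begin{equation}\label{chain}
\|F(u)-F(\tilde u)\|_{L^{p'}}\lesssim(\|u\|_{L^r}+\|\tilde u\|_{L^r})^\alpha\|u-\tilde u\|_{L^p},\qquad
\|F(u)\|_{W^{\kappa,p'}}\lesssim\|u\|_{L^r}^\alpha\|u\|_{W^{\kappa,p}}.
\end{equation}

\begin{prop}\label{cauchy}
Problem \eqref{NLKG} has a unique global solution in the class of Theorem \ref{main}, and it satisfies the local conservation laws of energy and momentum. Assume $E(u)\leq E$.
\begin{enumerate}
\item If $|I|\leq1$, then $\|u\|_{L^r(I;L^r)}\leq C(E)$.
\item If $\|u\|_{L^r(I;L^r)}\leq B$, then all the norms on the left of \eqref{str1}, taken on $I$, are at most $C(B,E)$. If $I=\R$, then $u$ scatters.
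\item If $E$ is small, then $S_\R(u)\lesssim E^{1/2}$.
\end{enumerate}
\end{prop}

\begin{proof}
On $\R^{d+1}$, finite energy solutions are global, propagate with speed at most one and obey the conservation laws. Their Strichartz norms on unit time intervals, in particular the $L^r$ norm, are bounded in terms of the energy. For $\alpha<\frac4{d-1}$ this is the classical local theory \cite{GV1}. For $\alpha=\frac4{d-1}$ it is Nakanishi's theorem \cite[Proposition 5.1]{Nak2}, which holds in all dimensions $d+1\geq3$ and even gives global bounds. Extend the data periodically in $y$ and multiply them by a cut-off equal to $1$ for $|y|\leq10$. By finite speed of propagation, the euclidean solution yields a solution to \eqref{NLKG} for $|t|\leq1$, together with (1). Conservation of energy allows us to iterate. Uniqueness follows from \eqref{str0} and \eqref{chain}.

For (2), split $I$ into intervals where the $L^r$ norm is small, and use \eqref{str1} and \eqref{chain}. If $I=\R$ we get $F(u)\in L^{p'}W^{1/2,p'}$, so $e^{it\omega}\psi(t)$ converges in $H^1$ as $t\to\pm\infty$. The same estimates and a continuity argument give (3).
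\end{proof}

The next lemma shows that, even for the energy-critical power, small-scale concentration alone cannot make the Strichartz norms large. The counting of intervals goes back to Bourgain \cite{Bou} and Tao \cite{Tao}.

\begin{lemma}\label{highfreq}
Let $\alpha>\frac4d$. For every $E$ there is $\eta>0$ such that, if $E(u)\leq E$ and $\sup_{t\in I}\|u(t)\|_{L^p}\leq\eta$, then $\|u\|_{Y(I)}\leq C(E)$.
\end{lemma}

\begin{proof}
By \eqref{decay}, \eqref{chain} and the Hardy-Littlewood-Sobolev inequality, the part of the Duhamel integral coming from an interval $J$ has $Y$ norm at most $C\|u\|_{Y(J)}^{1+\alpha}$. Fix $\delta>0$ with $C(2\delta)^{1+\alpha}\leq\delta/4$. Suppose that $I$ contains consecutive intervals $I_1,\dots,I_k$ with $\|u\|_{Y(I_j)}=\delta$, and call $I'$ their union. Let $z$ be the free solution with the same data as $u$ at $\inf I'$.

By \eqref{str1}, at most $C(E)$ indices satisfy $\|z\|_{Y(I_j)}>\delta/4$. By Proposition \ref{cauchy}, there is $k_0(E)$ such that any $k_0$ consecutive intervals have total length at least $1$. So we can fix $k=k(E)$ so large that, for some $j$,
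\[
|I_j|\geq1/k_0,\qquad\|z\|_{Y(I_{j+1})}\leq\delta/4.
\]
On $I_{j+1}$, the Duhamel integral over $I_j\cup I_{j+1}$ has $Y$ norm at most $\delta/4$. For the earlier times, fix $q\in(p,r)$. The kernel $|t|^{-2/p}\mathbf 1_{t\geq1/k_0}$ belongs to $L^a$ for all $a>p/2$. By Young's inequality, their contribution is at most
\[
C(E)\|u\|_{L^r(I';L^r)}^\alpha\|u\|_{L^q(I';W^{\sigma,p})}.
\]
We have $q>p$ and $\sigma<s+\frac1q$. So the last norm is obtained by interpolating, with some weight $\theta>0$, between $L^\infty L^p$ and one of the norms in \eqref{str1}. By Proposition \ref{cauchy}(2), the contribution is at most $C(E)\eta^\theta$. For small $\eta$ we get $\|u\|_{Y(I_{j+1})}\leq3\delta/4$, which is absurd. Thus $\|u\|_{Y(I)}\leq k\delta$.
\end{proof}

\begin{corollary}\label{control}
If $E(u)\leq E$ and $S_I(u)\leq B$, then $\|u\|_{L^r(I;L^r)}\leq C(B,E)$.
\end{corollary}

\begin{proof}
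If $\alpha=\frac4d$, then $r=p$. Otherwise, note that $u$ is Lipschitz in $L^2$ and bounded in $H^1$. Hence it is uniformly continuous in $L^p$, with a modulus depending only on $E$. So $\{t\in I:\|u(t)\|_{L^p}>\eta\}$ is covered by $C(B,E)$ unit intervals. Use Proposition \ref{cauchy}(1) on these and Lemma \ref{highfreq} in between.
\end{proof}

Theorem \ref{main} is therefore reduced to the bound $S_\R(u)\leq C(E)$. We also obtain a perturbation lemma in which no derivative falls on the nonlinearity.

\begin{lemma}\label{stab}
Let $u_n=\re\psi_n$ be solutions with bounded energy, and let $0\in I_n$. Let $\tilde u_n=\re\tilde\psi_n$ be bounded in $L^p\cap L^r$ on $I_n$, where $\tilde\psi_n$ solves \eqref{lin} with $G=F(\tilde u_n)+e_n$. Assume that $e_n\to0$ in $L^{p'}$ and $\psi_n(0)-\tilde\psi_n(0)\to0$ in $H^{1/2}$. Then $\psi_n-\tilde\psi_n\to0$ in $L^p\cap L^\infty H^{1/2}$ on $I_n$.
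\end{lemma}

\begin{proof}
On any interval $J\ni0$ where $S_J(u_n)\leq S_{I_n}(\tilde u_n)+1$, Corollary \ref{control} bounds the $L^r$ norm of $u_n$. Splitting $J$ and using \eqref{str0} and \eqref{chain}, we get the convergence on $J$, uniformly in $J$. By continuity we can take $J=I_n$.
\end{proof}

\section{Profiles}\label{sec:prof}

\subsection{The resonant system}
In this subsection $\alpha=\frac4d$, so $p=\alpha+2$. Define
\[
\cG(v)=\lim_{T\to\infty}\frac1{pT}\int_0^T\|\re e^{-i\tau A}v\|^p_{L^p(\T)}\,d\tau.
\]
The means $\cG(v)$ and $\cN(v)$ exist for $v\in H^s(\T)$, since the integrands are almost periodic. The following lemma is proved in the Appendix.

\begin{lemma}\label{res}
The maps $\cG$ and $\cN$ extend continuously to $\h$. We have $\cG(v)\sim|v|^p$, $\cG'(v)w=\re\langle\cN(v),w\rangle$, $\cN(e^{i\theta A}v)=e^{i\theta A}\cN(v)$, and
\begin{equation}\label{lip}
|\cN(v)-\cN(w)|\lesssim(|v|+|w|)^\alpha|v-w|.
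\end{equation}
If $d\leq2$, then $\cN$ is a real-polynomial map of degree $\alpha+1$ and $\im\langle\cN(v),A^{-1}v\rangle=0$.
\end{lemma}

For an admissible pair $(q,\tilde q)$, scaling gives $\|e^{it\Delta/2m}\phi\|_{L^qL^{\tilde q}}\lesssim m^{1/q}\|\phi\|_{L^2}$. The inhomogeneous estimates lose one such factor for each pair \cite{KT}. So solutions to $i\partial_tv+\frac12A^{-1}\Delta v=A^{-1}g$ satisfy
\begin{equation}\label{strRS}
\|A^{1/2}v\|_{L^\infty L^2}+\|v\|_{L^p_{t,x}H^s_y}\lesssim\|A^{1/2}v(0)\|_{L^2}+\|g\|_{L^{p'}_{t,x}H^{-s}_y}.
\end{equation}
Since $|A^{1/2}v|^2=c\int_\R|e^{i\theta A}v-v|^2\theta^{-2}d\theta$, Lemma \ref{res} gives $|A^{1/2}\cN(v)|\lesssim|v|^\alpha|A^{1/2}v|$. The usual fixed point argument in $L^p$ now yields the following facts.
\begin{itemize}
\item Each datum in $\cE$ has a unique maximal solution $v\in\mathcal C(I;\cE)\cap L^p_{loc}(I;L^p)$, and $S(v)$ diverges at any finite endpoint of $I$.
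\item The \emph{mass} $\|Av\|_{L^2}^2$ is conserved, because $\im\langle\cN(v),Av\rangle=0$. The norm $\|A^{1/2}v\|_{L^p(J)}$ is bounded in terms of the mass and $S_J(v)$.
\item Small masses give small $S_\R(v)$, and the analogue of Lemma \ref{stab} holds. Together with conservation of mass, it gives continuous dependence in $\cE$.
\end{itemize}
If $\gamma(t)$ is a curve in $\R^d$ and $\dot\vartheta=\frac12|\dot\gamma|^2$, a direct computation shows that
\begin{equation}\label{accel}
\tilde v(t,x)=e^{-i(\dot\gamma\cdot x+\vartheta)A}v(t,x+\gamma(t))\quad\text{solves}\quad
i\partial_t\tilde v+\tfrac12A^{-1}\Delta\tilde v-(\ddot\gamma\cdot x)A\tilde v=A^{-1}\cN(\tilde v).
\end{equation}
In particular \eqref{RS} is Galilean invariant. Its \emph{symmetries} are generated by the Galilean boosts, the translations, the phases $e^{i\theta A}$ and the scalings $\lambda^{d/2}v(\lambda^2t,\lambda x)$. They preserve the mass and $S$.

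\subsection{Frames}
A \emph{frame} for \eqref{NLKG} is a sequence of centers $(t_n,x_n)\in\R\times\R^d$, scales $\lambda_n$ and velocities $\beta_n\in\R^d$. It is a \emph{unit frame} if $\lambda_n=1$ and $\beta_n=0$. It is a \emph{large frame} if $\lambda_n\to\infty$ and $\beta_n\to\beta$ with $|\beta|<1$. Large frames are only used when $\alpha=\frac4d$.

Translate the center to the origin. Let $\gamma_n=(1-|\beta_n|^2)^{-1/2}$, and let $B_n$ be the matrix which multiplies $\beta_n$ by $\gamma_n$ and fixes $\beta_n^\perp$. Put
\[
T=\frac t{\gamma_n\lambda_n^2},\qquad X=\frac{B_n(x-\beta_nt)}{\lambda_n},\qquad
\tau_n=\gamma_n(t-\beta_n\cdot x)=\lambda_n^2T-\lambda_n\beta_n\cdot X,
\]
so that $dt\,dx=\lambda_n^{d+2}dT\,dX$. If $\psi_n$ solves \eqref{lin} with source $G_n$, we consider the following functions of $(T,X)$:
\[
v_n=\lambda_n^{d/2}e^{i\tau_nA}\psi_n,\qquad g_n=\lambda_n^{2+d/2}e^{i\tau_nA}G_n.
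\]
This preserves the norms of $L^pH^s_y$ and $L^{p'}H_y^{-s}$ respectively. We write $\psi_n(0)=\Gamma_nv_n(0)$, and note that $\gamma_n^{1/2}\Gamma_n$ is unitary on $L^2$ and commutes with $A$. The \emph{profile} of $\psi_n$ in the frame is the weak $L^2$ limit of $v_n(0)$. If $\psi_n(0)$ is bounded in $H^1$, the profile belongs to $\cE$, and to $H^1$ in a unit frame.

A sequence $u_n$ \emph{vanishes} in the frame if $\lambda_n^{d/2}u_n\to0$ locally in measure in the variables $(T,X,y)$. It is \emph{tight} if, for every $\eps>0$ and all large $n$, it is within $\eps$ in $L^p\cap L^r$ of a sequence $u_n'$ such that $\lambda_n^{d/2}u_n'$ is bounded and supported in a fixed compact set of these variables. We have $|F(U+R)-F(U)-F(R)|\lesssim|U|^\alpha|R|+|U||R|^\alpha$. Hence, if $U_n$ is tight and $R_n$ vanishes and is bounded in $L^p\cap L^r$, then
\begin{equation}\label{orth}
\|F(U_n+R_n)-F(U_n)-F(R_n)\|_{L^{p'}}\to0.
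\end{equation}

\begin{lemma}\label{linlim}
Fix a large frame. Let $\psi_n(0)$ be bounded in $H^{1/2}$ with profile $\phi$, let $G_n$ be bounded in $L^{p'}$, and let $g_n\wto g$. Let $v$ solve $i\partial_Tv+\frac12A^{-1}\Delta v=A^{-1}g$ with $v(0)=\phi$.
\begin{enumerate}
\item We have $v_n\to v$ in $L^2_{loc}$.
\item Suppose that $\phi\in\cE$, that $v_n(0)=P_{\leq\sqrt{\lambda_n}}\phi$, and that the $g_n$ are bounded in $L^2$ and supported in a fixed compact set. Then $v_n\to v$ in $L^pH^s_y$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{str0}, $v_n$ is bounded in $L^pH^s_y$. So in (1) the modes with large $m$ are uniformly small in $L^2_{loc}$. In (2) those of $g_n$ are uniformly small in $L^{p'}H^{-s}_y$, and by density we may assume that $\phi$ has finitely many modes and $\hat\phi\in C_c^\infty$. It is thus enough to treat one eigenvalue $m$. Then
\[
i\partial_Tv_n=\Omega_n(D)v_n+\gamma_n\omega_n(D)^{-1}g_n,
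\]
where
\[
\omega_n(\zeta)=\sqrt{m^2+|m\gamma_n\beta_n+\lambda_n^{-1}B_n\zeta|^2},\qquad
\Omega_n(\zeta)=\gamma_n\lambda_n^2\big(\omega_n(\zeta)-m\gamma_n-\lambda_n^{-1}\beta_n\cdot B_n\zeta\big).
\]
The function $\Omega_n$ is convex. By Taylor's formula, $\Omega_n\to|\zeta|^2/2m$ and $\gamma_n/\omega_n\to1/m$ in $C^\infty_{loc}$.

\emph{High frequencies.} Fix $L$. By convexity, $|\nabla\Omega_n|\geq L/2m$ on $\{|\zeta|\geq L\}$ for large $n$. Split this region into $2d$ parts on which $\pm\partial_j\Omega_n\gtrsim L$. On each part $\Omega_n$ is injective in $\zeta_j$. Changing variables and using Plancherel's theorem, we get for every ball $\mathcal B$
\begin{equation}\label{locsm}
\|e^{-iT\Omega_n}P_{>L}\phi\|_{L^2(\R\times\mathcal B)}\leq C(m,|\mathcal B|)L^{-1/2}\|\phi\|_{L^2}.
\end{equation}
Combine this with \eqref{str0} and the Christ-Kiselev lemma \cite{CK}, which applies as $p'<2<p$. We find $P_{>L}v_n=O(L^{-1/2})$ in $L^2_{loc}$. In case (2), the dual form of \eqref{locsm} gives $P_{>L}v_n=O(L^{-1/2})$ in $L^p$. The same bounds hold for $v$.

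\emph{Low frequencies.} The kernels of $e^{-iT\Omega_n}P_{\leq L}$ and $e^{-iT\Omega_n}\gamma_n\omega_n^{-1}P_{\leq L}$ converge pointwise to their Schr\"odinger counterparts. By stationary phase they are $O(\langle T\rangle^{-d/2}\langle X/\langle T\rangle\rangle^{-d})$, and this function belongs to $L^p(\R^{1+d})$. Hence $P_{\leq L}v_n\to P_{\leq L}v$ pointwise and boundedly. In case (2) the sequence is also dominated by a fixed $L^p$ function. Letting $L\to\infty$ concludes the proof.
\end{proof}

\begin{prop}\label{nonlim}
\begin{enumerate}
\item Let $u_n$ be solutions with $E(u_n)$ and $S_{I_n}(u_n)$ bounded. If their profile is zero in a frame with $t_n\in I_n$, then $u_n\mathbf 1_{I_n}$ vanishes in that frame.
\item Fix a large frame and a global solution $v$ to \eqref{RS} with $v(0)=\phi\in\cE$ and $S_\R(v)<\infty$. Then $V_n=\lambda_n^{-d/2}\re e^{-i\tau_nA}v(T,X)$ is tight. If $\tilde\psi_n$ solves \eqref{lin} with source $F(V_n)$ and datum $\Gamma_nP_{\leq\sqrt{\lambda_n}}\phi$, then $\re\tilde\psi_n-V_n\to0$ in $L^p$.
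\end{enumerate}
\end{prop}

\begin{proof}
In a large frame, every $v\in L^pH^s_y$ satisfies
\begin{equation}\label{aver}
e^{i\tau_nA}F(\re e^{-i\tau_nA}v)\wto\cN(v)\quad\text{in }L^{p'}H^{-s}_y.
\end{equation}
For step functions of $(T,X)$ this is the definition of the mean value, and the general case follows by density.

(1) We may assume that the rescaled intervals converge to an interval $I$. In a large frame, apply Lemma \ref{linlim}(1) with $G_n=F(u_n)\mathbf 1_{I_n}$. The local convergence and \eqref{aver} show that $g=\cN(v)\mathbf 1_I$. As $v(0)=0$, uniqueness gives $v=0$. In a unit frame, local convergence follows from the Rellich and Ascoli theorems. The limit solves \eqref{NLKG} on $I$ with zero data, and belongs to $L^p\cap L^r$ by Corollary \ref{control}. So it is zero.

(2) Approximate $v$ in $L^pH^s_y$ by functions in $C_c(\R^{1+d};H^1_y)$. This proves tightness. By \eqref{str0} and \eqref{strRS}, it also reduces the claim to Lemma \ref{linlim}(2), where $g$ is identified by \eqref{aver}.
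\end{proof}

\begin{lemma}\label{inv}
Let $\alpha=\frac4d$. If $h_n$ is bounded in $H^1$ and $\|e^{-it\omega}h_n\|_{L^p}\geq c>0$, then $e^{-it\omega}h_n$ has a nonzero profile in some frame.
\end{lemma}

\begin{proof}
By \eqref{str0}, the modes with $m>m_0$ contribute $O(m_0^{-1/2})$ to the $L^p$ norm. So we may assume that $h_n$ has a single Fourier mode in $y$. After scaling the mass to $1$, we apply the euclidean inverse Strichartz theorem: \emph{if $h_n$ is bounded in $H^1(\R^d)$ and $\|e^{-it\langle\nabla\rangle}h_n\|_{L^p}\geq c$, there are $(t_n,x_n)$, $\lambda_n\gtrsim1$ and bounded $\nu_n\in\R^d$ such that
\[
\lambda_n^{d/2}e^{-i\lambda_n\nu_n\cdot x}(e^{-it_n\langle\nabla\rangle}h_n)(x_n+\lambda_nx)
\]
has a nonzero weak limit in $L^2$.} See \cite[Section 4]{IIO}, \cite[Theorem 4.9]{KSV} and the profile decomposition of \cite{CGM}, for $d=1$, $d=2$ and $d\geq3$ respectively. These papers use Lorentz boosts in place of modulations. The two forms are equivalent, since a bounded boost acts on the Fourier side by a smooth change of variables and a smooth weight; compare \cite[Lemma 2.8]{KSV}. If $\lambda_n$ is bounded we obtain a unit frame. Otherwise we obtain a large frame with $\gamma_n\beta_n=\nu_n$.
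\end{proof}

\begin{remark}\label{both}
For \eqref{RS}, a frame is a sequence of symmetries. After applying them we take $v_n$ to be the solution itself, and we define profiles, vanishing and tightness in the same way. Then \eqref{orth} holds for $\cN$ by \eqref{lip}. Lemma \ref{linlim}(1) and Proposition \ref{nonlim}(1) hold with $\Omega_n=|\zeta|^2/2m$ and with no averaging. Lemma \ref{inv} holds for bounded sequences in $\cE$: reduce to one mode by \eqref{strRS}, and use the inverse Strichartz theorem for the Schr\"odinger equation with $L^2$ data \cite{BV,KV}, which is the above statement with no restriction on $\lambda_n$ and $\nu_n$.
\end{remark}

\section{The critical element}\label{sec:crit}

Define the critical energy
\[
E_c=\sup\Big\{E:\ \sup_{E(u)\leq E}S_\R(u)<\infty\Big\}.
\]
Define the critical mass $M_c$ of \eqref{RS} in the same way, using maximal solutions. Both are positive. Theorems \ref{main} and \ref{mainRS} say that they are infinite.

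The next two lemmas are written for \eqref{NLKG}. By Remark \ref{both}, they also hold for \eqref{RS}, with the mass in place of the energy and with all time intervals intersected with the lifespan. For \eqref{RS} every frame plays the role of a unit frame. Theorem \ref{mainRS} is used only to exclude large frames for \eqref{NLKG}, so the argument is not circular.

\begin{lemma}\label{bubble}
Let $u_n$ be solutions with bounded energy and $S_{[0,\infty)}(u_n)\to\infty$. Then $u_n$ has a nonzero profile in some frame such that $t_n\geq0$ and $S_{[0,t_n]}(u_n)$ is bounded.
\end{lemma}

\begin{proof}
\emph{Case 1: $\alpha>\frac4d$.} Choose $I_n=[0,T_n]$ with $S_{I_n}(u_n)$ equal to a large constant. By Lemma \ref{highfreq} and Proposition \ref{cauchy}(2), there is $t_n\in I_n$ with $\|u_n(t_n)\|_{L^p}\geq\eta$. As $p$ is Sobolev subcritical, Lions' lemma gives a nonzero weak limit after translations in $x$; compare \cite[Lemma 3.1]{FH}.

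\emph{Case 2: $\alpha=\frac4d$.} Choose $I_n=[0,T_n]$ with $S_{I_n}(u_n)=\delta$, a small constant. Put $G_n=F(u_n)\mathbf 1_{I_n}$ and $h_n=\int e^{it\omega}\omega^{-1}G_n\,dt$, which is bounded in $H^1$. By Duhamel's formula and \eqref{str0},
\[
\delta^p=\int G_nu_n=\re\langle\omega h_n,\psi_n(0)\rangle_{L^2}+O(\delta^{2p-2}).
\]
So $\|h_n\|_{H^{1/2}}\gtrsim1$. Since $\|\omega^{1/2}h_n\|^2_{L^2}=\int\langle G_n,e^{-it\omega}h_n\rangle_{L^2}dt$, we get $\|e^{-it\omega}h_n\|_{L^p}\gtrsim1$. By Lemma \ref{inv}, $e^{-it\omega}h_n$ has a nonzero profile in some frame.

Test this profile against a function $\phi$ with one mode and $\hat\phi\in C_c^\infty$. Let $z_n$ be the free wave equal to $\Gamma_n\phi$ at the center of the frame. For a suitable $\phi$,
\[
\int\langle G_n,z_n\rangle_{L^2}\,dt=\langle\omega h_n,z_n(0)\rangle_{L^2}\not\to0.
\]
The sequence $z_n$ is tight. This is clear in a unit frame, and follows from Lemma \ref{linlim}(2) in a large one. Hence $u_n\mathbf 1_{I_n}$ does not vanish in the frame. In particular $\operatorname{dist}(t_n,I_n)=O(\lambda_n^2)$. Move the center along the line $X=0$ so that $t_n\in I_n$. This shifts $T$ by a bounded amount and does not affect vanishing. By Proposition \ref{nonlim}(1), the profile of $u_n$ in the new frame is nonzero.

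For \eqref{RS}, argue as in Case 2 with $G_n=\cN(v_n)\mathbf 1_{I_n}$, with $A$ in place of the weight $\omega$, and with $\re\langle\cN(v),v\rangle\sim|v|^p$.
\end{proof}

\begin{lemma}\label{PS}
Assume that $E_c<\infty$ and, if $\alpha=\frac4d$, that Theorem \ref{mainRS} holds. Let $u_n$ be solutions with $\limsup E(u_n)\leq E_c$, such that $S_{(-\infty,0]}(u_n)$ and $S_{[0,\infty)}(u_n)$ tend to infinity. Suppose that they have a profile $\phi\neq0$ in a frame centered at the origin. Then this is a unit frame and $\psi_n(0)\to\phi$ in $H^1$. The solution with datum $\phi$ has energy $E_c$ and infinite $S$ norm on both half-lines.
\end{lemma}

\begin{proof}
Let $\phi_n=\phi$ in a unit frame and $\phi_n=\Gamma_nP_{\leq\sqrt{\lambda_n}}\phi$ in a large frame. Let $R_n$ be the solution with datum $\psi_n(0)-\phi_n$. Its profile is zero. We claim that
\[
E(u_n)=e+E(R_n)+o(1)\qquad\text{for some }e>0.
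\]
In a unit frame this holds with $e=E(\phi)$, by weak convergence and the Brezis-Lieb lemma. In a large frame, $\|\phi_n\|_{L^p}\to0$ by Bernstein's inequality, and $\omega_n=m\gamma_n+O(\lambda_n^{-1/2})$ on $|\zeta|\leq2\sqrt{\lambda_n}$. So $\|\omega\phi_n\|^2_{L^2}$ and $\langle\omega\psi_n(0),\omega\phi_n\rangle_{L^2}$ both tend to $(\lim\gamma_n)\|A\phi\|^2_{L^2}=:2e$, and the claim follows.

By the definition of $E_c$, $S_\R(R_n)$ is bounded. By Proposition \ref{nonlim}(1), $R_n$ vanishes. In a unit frame, let $U_n=U$ be the solution with datum $\phi$. In a large frame, let $U_n=\re\tilde\psi_n$ be given by Theorem \ref{mainRS} and Proposition \ref{nonlim}(2).

Suppose that $U_n$ is bounded in $L^p$ on one of the two half-lines. Then it is tight there, and it solves the equation up to an error tending to zero in $L^{p'}$. By \eqref{orth} and Lemma \ref{stab}, applied to $U_n+R_n$, the sequence $u_n$ is bounded in $L^p$ on that half-line. This is a contradiction. Therefore the frame is a unit frame, and $U$ has infinite norm on both half-lines. It follows that $e\geq E_c$, so $e=E_c$ and $E(R_n)\to0$.
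\end{proof}

\begin{definition}\label{AP}
A nonzero maximal solution $v$ to \eqref{RS}, with lifespan $I$, is \emph{almost periodic} if there are a locally Lipschitz function $N:I\to(0,\infty)$ and a curve $x\in C^{1,1}_{loc}(I;\R^d)$ with the following properties. We have $|\dot N|+|\ddot x|\lesssim N^3$, the integral $\int N^2dt$ diverges at both ends of $I$, and the functions
\[
z\mapsto N^{-d/2}e^{-iN^{-1}(\dot x\cdot z)A}\,v(t,x(t)+z/N),\qquad t\in I,
\]
form a precompact subset of $\cE$.
\end{definition}

By the local theory, the restrictions of such a solution to the intervals $J$ with $\int_JN^2\leq1$ form, after normalization, a precompact subset of $L^p$. In particular $S_J(v)\lesssim1$ on these intervals, and $S_J(v)\to0$ uniformly as $\int_JN^2\to0$.

\begin{theorem}\label{minimal}
\begin{enumerate}
\item If $M_c<\infty$, then \eqref{RS} has an almost periodic solution.
\item Under the first assumption of Lemma \ref{PS}, there are a nonzero solution $u$ to \eqref{NLKG} and a path $x(t)\in\R^d$ such that $\{(u,\partial_tu)(t,\cdot+x(t)):t\in\R\}$ is precompact in $H^1\times L^2$.
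\end{enumerate}
\end{theorem}

\begin{proof}
We start with (2). Take solutions with $E(u_n)\leq E_c+\frac1n$ and $S_\R(u_n)\to\infty$. Translate them in time so that the norm diverges on both half-lines. This property persists if we move the origin to the center given by Lemma \ref{bubble}. Lemma \ref{PS} then yields a solution $u$ of energy $E_c$ with infinite norm on both half-lines.

Given any sequence $t_n$, apply the two lemmas to $u(t_n+\cdot)$. We obtain $t_n'\geq t_n$, with $S_{[t_n,t_n']}(u)$ bounded, such that $\psi(t_n',\cdot+x_n)$ converges in $H^1$. The limit is the datum of a solution with infinite norm on $(-\infty,0]$. By Lemma \ref{stab}, $t_n'-t_n$ is bounded, and $\psi(t_n,\cdot+x_n)$ converges in $H^{1/2}$. The limit has energy $E_c$, so the convergence holds in $H^1$. This proves (2).

The same argument gives a solution $v$ to \eqref{RS}, with infinite norm in both time directions, whose orbit is precompact modulo symmetries. The phases $e^{i\theta A}$ can be dropped, as they form a precompact group for the strong operator topology. Let $N(t),x(t),\xi(t)$ be the scale, position and velocity parameters. If one of these parameters leaves every compact set, the corresponding symmetries tend weakly to zero. So the local theory gives the usual local constancy property \cite[Section 5]{KV}: for $|t-t_0|\leq cN(t_0)^{-2}$,
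\[
N(t)\sim N(t_0),\qquad|\xi(t)-\xi(t_0)|\lesssim N(t_0),\qquad|x(t)-x(t_0)-(t-t_0)\xi(t_0)|\lesssim N(t_0)^{-1}.
\]
Glue the constants $N(t_0)$ and the affine functions $x(t_0)+(t-t_0)\xi(t_0)$ with a partition of unity adapted to these intervals. This gives parameters as in Definition \ref{AP}. The integral $\int N^2$ diverges at both ends because $S(v)$ does.
\end{proof}

\section{Rigidity}\label{sec:rig}

\subsection{The Klein-Gordon equation}
We use a virial argument in the spirit of \cite{IMN,KSV}. It needs neither a Lorentz boost nor a restriction on $d$.

\begin{prop}\label{rigKG}
There is no solution as in Theorem \ref{minimal}(2).
\end{prop}

\begin{proof}
Let $e$, $q$ and $\Theta$ be the integrals over $(x_2,\dots,x_d,y)$ of the energy density, of $-\partial_tu\,\partial_1u$, and of
\[
(\partial_1u)^2+\tfrac12\big((\partial_tu)^2-|\nabla u|^2-u^2\big)-\tfrac1{\alpha+2}|u|^{\alpha+2}.
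\]
Here $\nabla=\nabla_{x,y}$. Then $\partial_te+\partial_1q=0$ and $\partial_tq+\partial_1\Theta=0$. Put $P=\int q$ and $c=P/E$.

We may assume $x(0)=0$. The path $x(t)$ is locally bounded, by continuity of the flow. Given $\eps>0$, choose $R_\eps$ so that the energy in $|x-x(t)|\geq R_\eps$ is always at most $\eps$. Given $T$, let $R=R_\eps+\sup_{[0,T]}|x_1(t)-ct|$ and $\chi_R(z)=\max(-R,\min(z,R))$. On $[0,T]$,
\[
\frac d{dt}\int\chi_R(x_1-ct)e=O(\eps),\qquad\int\chi_R(x_1-ct)e=E\,(x_1(t)-ct)+O(R_\eps+\eps R).
\]
Hence $R\lesssim R_\eps+\eps T$. Moreover, $\int\chi_R(x_1-ct)q$ is $O(R)$ and has derivative $\int\Theta-cP+O(\eps)$. So the average of $\int\Theta$ over $[0,T]$ tends to $P^2/E$.

Denote by $[\,\cdot\,]$ the limit of the time average of the space integral, along a suitable sequence $T\to\infty$. Since $\int u\,\partial_tu$ is bounded,
\begin{equation}\label{equi}
[(\partial_tu)^2]=[|\nabla u|^2+u^2+|u|^{\alpha+2}].
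\end{equation}
Let $U=[(\partial_1u)^2]$ and $G=\frac\alpha{2(\alpha+2)}[|u|^{\alpha+2}]$. By \eqref{equi} we have $P^2/E=U+G$, $[(\partial_tu)^2]=E+G$ and $E\geq U+G$. The Cauchy-Schwarz inequality gives $E(U+G)=P^2\leq(E+G)U$, that is $G(E-U)\leq0$. Thus $G=0$. By compactness $[|\nabla u|^2+u^2]=0$, and \eqref{equi} gives $E=0$, a contradiction.
\end{proof}

It remains to exclude almost periodic solutions to \eqref{RS}. From now on $\alpha=\frac4d$, $v$ is such a solution, and
\[
K(J)=\int_JN^3\,dt.
\]

\subsection{A long-time estimate}\label{sec:long}
Let $J_0\subset I$ be a compact interval and let $\gamma$ be a curve on $J_0$ such that
\begin{equation}\label{adm}
N|\gamma-x|+N^{-1}|\dot\gamma-\dot x|+N^{-3}(|\ddot\gamma|+|\dot N|)\leq C_0.
\end{equation}
Put $b=\ddot\gamma$. In this subsection we write $v$ for the function $\tilde v$ of \eqref{accel}. The functions $N^{-d/2}v(t,\cdot/N)$ lie in a compact set $\cK\subset\cE$, which depends only on the solution and on $C_0$. The linear flow in \eqref{accel} is conjugate to the free one, so it obeys the same Strichartz estimates. On the eigenspace of $m$ it shifts frequencies by $-m\int b$.

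Fix a positive, bounded, nonincreasing function $\eps$ with
\[
\sup_{\phi\in\cK}\|AP_{>\rho/4}\phi\|_{L^2}^2\leq\eps(\rho),\qquad\eps(\rho/2)\leq\sqrt2\,\eps(\rho),\qquad\lim_{\rho\to\infty}\eps(\rho)=0.
\]
(If $\eps_0$ has all these properties but the second, take $\eps(\rho)=\sup_{\theta\leq1}\theta^{1/2}\eps_0(\theta\rho)$.) For $h\in\R^d$, write $w^h=w(t,\cdot+h)$. Let $W=|v|^\alpha$ and, for $J\subset J_0$,
\[
\|w\|_{\cX(J)}^2=\sup_{z\in\R^d}\int_J\!\int W^z|w|^2\,dx\,dt,\qquad
D_J(L)=\sum_{j\geq0}2^{-j}\|P_{>2^{-j}L}v\|_{\cX(J)}.
\]
We have $\|w\|_{\cX(J)}\leq S_J(v)^{\alpha/2}\|w\|_{L^p}$. The norm $\cX$ is translation invariant, so convolution with integrable kernels is bounded on it. Decompose $P_{\leq L}v$ dyadically, and note that $|v^h-v|^p\lesssim(W+W^h)|v^h-v|^2$. This gives
\begin{equation}\label{diff}
\|v^h-v\|_{\cX(J)}+\|v^h-v\|_{L^p(J)}^{p/2}\lesssim(1+L|h|)D_J(L).
\end{equation}
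Averaging in $h$ against $k_L$ and $\nabla k_L$, we obtain for $w=P_{>L}v$ and for $w=L^{-1}\nabla P_{\leq L}v$
\begin{equation}\label{diff2}
\|w\|_{\cX(J)}+\|w\|_{L^p(J)}^{p/2}\lesssim D_J(L).
\end{equation}

\begin{prop}\label{long}
There is $\delta>0$, depending only on the solution and on $C_0$, such that for all compact intervals $J\subset J_0$, all $t_0\in J$ and all $L>0$,
\begin{equation}\label{LT}
D_J(L)^2\leq C(d)\,B(L)^2,\qquad B(L)^2:=\eps\Big(\frac L{N(t_0)}\Big)+\frac1{\delta L}\int_J\eps\Big(\frac LN\Big)N^3\,dt.
\end{equation}
\end{prop}

\begin{proof}
We choose, in this order, a small $\eta$, a small $\theta$, a large $\rho$ and a small $\delta$. Implicit constants are independent of all four. For $V>0$, consider the following smoothing property for waves of velocity at least $V$.

\medskip
\noindent$(\mathrm S_V)$ \emph{Let $J\subset J_0$ satisfy $K(J)\leq\delta V$, let $t'\in J$ and $z\in\R^d$, and let $m$ be an eigenvalue of $A$. If
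\begin{equation}\label{linw}
i\partial_tw+\tfrac1{2m}\Delta w-m(b\cdot x)w=G
\end{equation}
on $J$ with $G=m^{-1}(W^z)^{1/2}g$, then}
\[
\|P_{>mV}w\|_{\cX(J)}\leq\eta\big(m^{1/2}\|w(t')\|_{L^2}+\|g\|_{L^2(J\times\R^d)}\big).
\]

We first show that $(\mathrm S_V)$ implies \eqref{LT}. We then prove $(\mathrm S_V)$ by induction on $V$.

\step1 \emph{If $(\mathrm S_V)$ holds for all $V\leq L_0$, then \eqref{LT} holds for all $L\leq L_0$.}

For each $m$, split $J$ into $\lceil mK(J)/\delta L\rceil$ intervals $J'$ with equal values of $K$. On each $J'$ the frequencies of the mode $m$ shift by at most $C_0\delta L\leq L/2$. So $P_{>L}v_m=P_{>L}w$, where $w$ solves \eqref{linw} with datum $P_{>L/4}v_m(t')$ and source $m^{-1}P_{>L/4}\cN(v)_m$. If there is only one interval, take $t'=t_0$. Otherwise $K(J')\geq\delta L/2m$, and we take $t'\in J'$ minimizing $\|P_{>L/4}v_m(t')\|_{L^2}$. Then
\[
\sum_m\sum_{J'}m\|P_{>L/4}v_m(t')\|_{L^2}^2\leq\|AP_{>L/4}v(t_0)\|_{L^2}^2+\frac2{\delta L}\int_J\|AP_{>L/4}v\|_{L^2}^2N^3dt\leq2B(L)^2.
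\]
For the source, write $P_{>L/4}\cN(v)=\int k_{L/4}(h)(\cN(v)-\cN(v^h))\,dh$. By \eqref{lip} and \eqref{diff},
\[
\cN(v)-\cN(v^h)=W^{1/2}g_1+(W^h)^{1/2}g_2,\qquad\|g_i\|_{L^2(J\times\R^d)}\lesssim(1+L|h|)D_J(L).
\]
Apply $(\mathrm S_{L/m})$ on each $J'$, sum the squares over $m$ and $J'$, and use Minkowski's inequality in $h$. We obtain
\[
\|P_{>L}v\|_{\cX(J)}\lesssim\eta\big(B(L)+D_J(L)\big).
\]
The quantity $Q=\sup_{L\leq L_0}\|P_{>L}v\|_{\cX(J)}/B(L)$ is finite. Since $B(2^{-j}L)\leq2^{3j/4}B(L)$, we have $D_J(L)\lesssim QB(L)$. Thus $Q\leq C(d)\eta(1+Q)$. We fix $\eta=\eta(d)$ so that $Q\leq1$, and \eqref{LT} follows.

\step2 \emph{Start of the induction.}

Let $K(J)\leq\delta V$ and put $M=\theta V$. Suppose that $N\geq M/\rho$ at some point of $J$. The oscillation of $N$ on $J$ is at most $C_0\delta V\leq M/2\rho$. So $N\geq M/2\rho$ on $J$, and $\int_JN^2\leq2\rho\delta/\theta$. For small $\delta$, the norm $S_J(v)$ is then as small as we wish. The estimate in $(\mathrm S_V)$ follows from H\"older's inequality and the $L^p$ Strichartz estimate.

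This proves $(\mathrm S_V)$ for $V\leq\rho\theta^{-1}\min_{J_0}N$. So we may assume that $(\mathrm S_{V'})$ holds for all $V'\leq V/2$, and that
\[
N\leq M/\rho\quad\text{on }J.
\]

\step3 \emph{Splitting of the potential.}

We claim that $W\lesssim W_1+W_2$ on $J$, with nonnegative $W_1,W_2$ as follows. The norm of $W_2$ is at most $\theta$, in $L^{(d+2)/2}_{t,x}$ if $d\leq2$ and in $L^\infty_tL^{d/2}_x$ if $d\geq3$. For each coordinate $x_j$ there is a Hilbert space valued function $a(t,x_j)$, with spectrum in $[-2M,2M]$, such that $\varphi=\int_{-\infty}^{x_j}|a|^2$ satisfies
\begin{equation}\label{escape}
W_1\lesssim M|a|^2,\qquad\varphi\lesssim1,\qquad|\partial_t\varphi|\leq|a||\partial_ja|+e(t),\qquad\int_Je\,dt\lesssim1.
\end{equation}

\emph{Case $d\geq3$.} Let $W_1$ be the restriction of $W$ to $\{|x|\leq R/N,\ W\leq RN^2\}$, and let $W_2=W-W_1$. By compactness of $\cK$, $\|W_2\|_{L^{d/2}}\leq\theta$ for $R=R(\theta)$ large. Take $a=M^{-1/2}Na_0(Nx_j)$, where $a_0$ is a Schwartz function with spectrum in $[-1,1]$ and $|a_0|^2\geq R$ on $[-R,R]$. Then $\varphi\leq C_R/\rho$ and $|\partial_t\varphi|\leq C_R|\dot N|/M$. So \eqref{escape} holds for $\rho$ large and $\delta$ small.

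\emph{Case $d\leq2$.} Let $\uv=P_{\leq M}v$, $W_1=|\uv|^\alpha$ and $W_2=|v-\uv|^\alpha$. By the induction hypothesis and Step 1,
\[
D_J(M)^2\lesssim\eps(\rho)(1+1/\theta).
\]
This is as small as we wish for $\rho$ large, so \eqref{diff2} gives the bound on $W_2$. Let $a$ be $\uv$, viewed as a function of $x_j$ with values in $L^2(\R^{d-1};\h)$. Then $\varphi\lesssim1$. Bernstein's inequality gives $W_1\lesssim M|a|^2$: use it in the other variable if $d=2$, and in the form $|\uv|^2\lesssim M$ if $d=1$. By \eqref{accel} and the last assertion of Lemma \ref{res},
\[
\partial_t|\uv|^2+\operatorname{div}\im\langle\nabla\uv,A^{-1}\uv\rangle
=2\im\big\langle A^{-1}(P_{\leq M}\cN(v)-\cN(\uv))+A[P_{\leq M},b\cdot x]v,\ \uv\big\rangle.
\]
Let $e(t)$ be the $L^1_x$ norm of the right-hand side. The commutator contributes $O(|b|/M)$, whose integral is $O(C_0\delta/\theta)$. Since $\int k_M(h)(v^h-\uv)\,dh=0$ and $\cN$ is a polynomial,
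\begin{align*}
|\uv|\,|P_{\leq M}\cN(v)-\cN(\uv)|&=|\uv|\Big|\int k_M(h)\big(\cN(v^h)-\cN(\uv)-\cN'(\uv)(v^h-\uv)\big)dh\Big|\\
&\lesssim\int|k_M(h)|\big(W^h|v^h-\uv|^2+|v^h-\uv|^p\big)dh.
\end{align*}
By \eqref{diff} and \eqref{diff2}, the space-time integral of this is $O(D_J(M)^2)$. This proves \eqref{escape}.

\step4 \emph{A positive commutator.}

Let $\cX_1,\cX_2$ be defined like $\cX(J)$, with $W_1,W_2$ in place of $W$. Put $L=mV$. On $\{|\zeta|\geq L/2\}$, take a partition of unity by real functions $\chi_{j,\pm}(\zeta/\Lambda)$, where $\Lambda\in\{L,2L,4L,\dots\}$, $\chi_{j,\pm}\in C_c^\infty(\{\pm\zeta_j>c\})$ and $c=c(d)>0$. The operators
\[
\Pi(t)=\chi_{j,\pm}\Big(\Lambda^{-1}\Big(D+m\int_{t'}^tb\Big)\Big)
\]
commute with the flow of \eqref{linw}, and $P_{>L}=P_{>L}\sum\Pi(t)$ on $J$. Their kernels are dominated by time-independent functions which are bounded in $L^1$.

Fix one of them, say with the sign $+$, and let $w'=\Pi w$ for a solution $w$ to \eqref{linw}. The spectrum of $w'$ lies in $\zeta_j\geq c\Lambda/2$. For every $z$,
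\[
\frac d{dt}\int\varphi^z|w'|^2=\frac1m\int|a^z|^2\im\langle\partial_jw',w'\rangle+\int\partial_t\varphi^z|w'|^2+2\im\int\varphi^z\langle\Pi G,w'\rangle.
\]
The function $a^z\otimes w'$ has spectrum in $\zeta_j\geq c\Lambda/2-2M\geq c\Lambda/4$. Therefore
\[
\int|a^z|^2\im\langle\partial_jw',w'\rangle\geq\frac{c\Lambda}4\int|a^z|^2|w'|^2-\int|a^z||\partial_ja^z||w'|^2.
\]
Let $Q'=\sup_z\int_J\int|a^z|^2|w'|^2$, which is finite. As $\partial_ja$ is the convolution of $a$ with a kernel of $L^1$ norm $O(M)$, we have $\int_J\int|a^z||\partial_ja^z||w'|^2\lesssim MQ'$. Integrate in time and use \eqref{escape} and the $L^2$ identity for $w'$. For any $t''\in J$ we get
\[
\frac\Lambda mQ'\lesssim MQ'+\|w'(t'')\|_{L^2}^2+\int_J\!\int|\Pi G||w'|.
\]
Since $M\leq\theta\Lambda/m$, the first term on the right is absorbed. Thus
\begin{equation}\label{comm}
\|w'\|_{\cX_1}^2\lesssim MQ'\lesssim\frac{\theta L}\Lambda\Big(\|w'(t'')\|_{L^2}^2+\int_J\!\int|\Pi G||w'|\Big).
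\end{equation}

\step5 \emph{End of the induction.}

By linearity it suffices to consider two cases.

\emph{Case 1: $G=m^{-1}(W_2^z)^{1/2}g$, with arbitrary data.} Put $\mathcal Z=m^{1/2}\|w(t')\|_{L^2}+\|g\|_{L^2}$. Use the Strichartz estimate in $L^p_{t,x}$ if $d\leq2$, and the endpoint estimate \cite{KT} in $L^2_tL^{2d/(d-2)}_x$ if $d\geq3$. This norm of $w$, and of $w'$, is $O(\mathcal Z)$. By H\"older's inequality and \eqref{comm},
\[
\|w\|_{\cX_2}\lesssim\theta^{1/2}\mathcal Z,\qquad\|w'\|_{\cX_1}\lesssim(\theta L/\Lambda)^{1/2}\mathcal Z.
\]
These bounds remain valid if the datum is prescribed at another time of $J$.

\emph{Case 2: $G=m^{-1}(W_1^z)^{1/2}g$ and $w(t')=0$.} Now $\int_J\int|\Pi G||w'|\lesssim\|g\|_{L^2}\|w'\|_{\cX_1}$, so \eqref{comm} gives $\|w'\|_{\cX_1}\lesssim(\theta L/\Lambda)\|g\|_{L^2}$. On each side of $t'$, the adjoint of the map $g\mapsto(W_2^{z'})^{1/2}w'$ is the map estimated in Case 1, with zero datum at the endpoint of $J$. Hence $\|w'\|_{\cX_2}\lesssim(\theta L/\Lambda)^{1/2}\|g\|_{L^2}$.

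Summing the geometric series in $\Lambda$, we obtain the estimate in $(\mathrm S_V)$ with constant $O(\theta^{1/2})$. This is at most $\eta$ for small $\theta$.
\end{proof}

\subsection{A Morawetz-type estimate}
We use the time variable $\tau$ defined by $d\tau=N^2dt$. It ranges over $\R$, the function $\log N$ is Lipschitz in $\tau$, and $K(J)=\int_JN\,d\tau$.

\begin{prop}\label{mor}
There is $C$ such that $K([t_0,t_1])\leq C(N(t_0)+N(t_1))$ for all $t_0<t_1$ in $I$.
\end{prop}

\begin{proof}
Otherwise there is a sequence of intervals $J=[t_0,t_1]$ along which $K/(N(t_0)+N(t_1))\to\infty$, where $K=K(J)$. Their $\tau$-lengths tend to infinity, so $\sup_JN\lesssim K$. We choose, in this order, three large constants $R_0$, $\ell$ and $\Lambda$. In Steps 1--3, the constants $c,C$ and the implicit constants are independent of all three. The constants $C'$ may depend on $R_0$ and $\ell$.

\step1 \emph{The radius.}

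The following is a closed form of the smoothing procedure of \cite{Dfoc}. Let
\[
n(\tau)=\max_{-\ell\leq\tau'\leq0}\ \min_{0\leq\tau''\leq\ell}N(\tau+\tau'+\tau'').
\]
Then $e^{-C\ell}N\leq n\leq N$, and $\log n$ has the same Lipschitz bound as $\log N$. The set $\{n>\mu\}$ is the union of the components of $\{N>\mu\}$ of length greater than $\ell$. So $n$ is locally constant on $\{n<N\}$, and the coarea formula gives
\begin{equation}\label{TV}
\int_J|\dot n|\,dt\leq\frac2\ell\int_JnN^2dt+N(t_0)+N(t_1).
\end{equation}
Put $R=R_0/n$ and $\Phi(t,x)=\sqrt{R(t)^2+|x|^2}$. Since $n=N$ almost everywhere on $\{\dot n\neq0\}$, we have $\dot R^2/R\lesssim R_0|\dot n|$.

\step2 \emph{The center.}

Consider the vector field $\mathfrak m(t,z)=\int\nabla\Phi(t,x-z)|Av(t,x)|^2dx$. It is minus the gradient of a strictly convex function of $z$. For $R_0$ large, compactness shows that it points inward on the sphere $|z-x(t)|=R$. So it has a unique zero $z(t)$, which is continuous in $t$ and satisfies $|z(t)-x(t)|\leq R$. Define $\gamma$ on $J$ by the linear boundary value problem
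\[
\ddot\gamma=\kappa N^4(\gamma-z(t)),\qquad\gamma(t_0)=x(t_0),\quad\gamma(t_1)=x(t_1),
\]
where $\kappa>0$ is a constant. By monotonicity of $\mathfrak m$,
\begin{equation}\label{force}
-\ddot\gamma\cdot\mathfrak m(t,\gamma)\geq0.
\end{equation}
The difference $h=\gamma-x$ satisfies $|\ddot h-\kappa N^4h|\leq(\kappa+C)N^4R$. Let $\bar R$ be a mollification of $R$ at unit scale in $\tau$. Then $\bar R\sim R$ and $|\ddot{\bar R}|\leq CN^4\bar R$. Fix $\kappa\geq2C$. The maximum principle, with a multiple of $\bar R$ as barrier, gives
\[
|\gamma-x|\leq CR.
\]
Hence $|h|\leq C'/N$ and $|\ddot h|\leq C'N^3$, and by interpolation $|\dot h|\leq C'N$. So \eqref{adm} holds with $C_0=C'$ independent of $J$. We now adopt the notation of Section \ref{sec:long} for this curve. Then \eqref{force} reads $-b\cdot\int\nabla\Phi\,|Av|^2\geq0$.

\step3 \emph{The identity.}

Let $L=\Lambda K$ and $\uv=P_{\leq L}v$. Then $iA\partial_t\uv+\frac12\Delta\uv=\cN(\uv)+(b\cdot x)A^2\uv+e_1+e_2$, with
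\[
e_1=P_{\leq L}\cN(v)-\cN(\uv),\qquad e_2=A^2[P_{\leq L},b\cdot x]v.
\]
Define $\mathcal M(t)=\int\nabla\Phi\cdot\im\langle\nabla\uv,A\uv\rangle\,dx$. Using $\re\langle\cN(\uv),\uv\rangle=p\,\cG(\uv)$, we compute
\begin{align*}
\dot{\mathcal M}={}&\int\sum_{j,k}\partial_{jk}\Phi\,\re\langle\partial_j\uv,\partial_k\uv\rangle+\int\nabla\partial_t\Phi\cdot\im\langle\nabla\uv,A\uv\rangle+\alpha\int\Delta\Phi\,\cG(\uv)-\frac14\int\Delta^2\Phi\,|\uv|^2\\
&-b\cdot\int\nabla\Phi\,|A\uv|^2+\re\int\langle e_1+e_2,\,2\nabla\Phi\cdot\nabla\uv+\Delta\Phi\,\uv\rangle.
\end{align*}
We have $\nabla^2\Phi\geq R^2\Phi^{-3}$ and $|\nabla\partial_t\Phi|=|\dot R|R|x|\Phi^{-3}$. So the sum of the first two terms is at least $-C\dot R^2/R\geq-CR_0|\dot n|$.

For large $\Lambda$, a fixed part of the $L^2$ norm of $\uv$ lies in a ball of radius $C/N$ centered at $x(t)-\gamma(t)$. On this ball $\Delta\Phi\gtrsim1/R$. By H\"older's inequality, the third term is at least $cN^2/R=c\,nN^2/R_0$. The fourth is $O(R^{-3})=O(nN^2/R_0^3)$. We now fix $R_0$ large, and then $\ell$ large. By \eqref{TV}, the integral over $J$ of the first line is at least
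\begin{equation}\label{bulk}
\frac c{2R_0}\int_JnN^2dt-CR_0(N(t_0)+N(t_1))\geq K/C'-o(K).
\end{equation}

\step4 \emph{The errors.}

Constants may now depend on $R_0$ and $\ell$, but not on $\Lambda$. The symbol $o(\cdot)$ refers to the sequence of intervals, with $\Lambda$ fixed. Note that $L/N\geq c\Lambda$ on $J$, that $|\nabla\Phi|\leq1$ and that $\Delta\Phi\lesssim N$.

By \eqref{force}, the term containing $b$ is at least $-CN^3\eps(c\Lambda)^{1/2}$. The commutator in $e_2$ is a Fourier multiplier of size $|b|/L$ supported in $L\leq|\zeta|\leq2L$. Placing one factor $A$ on each side of the scalar product, we see that $e_2$ contributes $O(N^3\eps(c\Lambda)^{1/2})$.

For $e_1$, write $D=D_J(L)$ and
\[
|e_1|\lesssim\int|k_L(h)|\,|\cN(v^h)-\cN(v)|\,dh+W|v-\uv|+|v-\uv|^{p-1}.
\]
By \eqref{lip}, \eqref{diff} and \eqref{diff2}, $\int_J\int|e_1||w|\lesssim D\|w\|_{\cX(J)}+D^{2/p'}\|w\|_{L^p(J)}$ for any $w$. For $w=\nabla\uv$ this is $O(LD^2)$ by \eqref{diff2}. For $w=N\uv$, summing over intervals of unit $\tau$-length shows that both norms of $w$ are $O(K)$. So $e_1$ contributes $O(K(\Lambda D^2+D+D^{2/p'}))$. Since $L/N(t_0)\to\infty$, Proposition \ref{long} gives
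\[
\Lambda D^2\lesssim\eps(c\Lambda)+o(1).
\]

Finally, $L/N(t_i)\to\infty$ and compactness give $|\mathcal M(t_i)|\lesssim\|\nabla\uv(t_i)\|_{L^2}=o(L)=o(K)$ for $i=0,1$. Integrate the identity over $J$, divide by $K$ and pass to the limit. By \eqref{bulk} we get $1\lesssim\eps(c\Lambda)^{1/2}$, which is false for large $\Lambda$.
\end{proof}

\subsection{Extinction of the minimal element}

\begin{prop}\label{rigRS}
The system \eqref{RS} has no almost periodic solution.
\end{prop}

\begin{proof}
\textbf{Step 1.} \emph{Reduction to a self-similar solution.}

We claim that we may assume
\begin{equation}\label{ss}
\int_\tau^\infty N\,d\tau'\leq CN(\tau)\qquad\text{for all }\tau.
\end{equation}
If $\liminf_{\tau\to\infty}N<\infty$, Proposition \ref{mor} gives $\int_0^\infty N\,d\tau<\infty$. Then the lower limit is zero, and \eqref{ss} follows from the same proposition. If $\liminf_{\tau\to-\infty}N<\infty$, we replace $v$ by $\bar v(-t)$. Otherwise $N$ attains its minimum at some $\tau_*$, and $\int_\tau^{\tau_*}N\leq2CN(\tau)$ for $\tau\leq\tau_*$. Normalize $v$ by symmetries at times $\tau_k\to-\infty$. By compactness and continuous dependence the solutions converge, and by Ascoli's theorem so do their parameters. The limit is almost periodic and satisfies \eqref{ss}.

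Let $J_k=\{k\leq\tau\leq k+1\}$ and let $N_k$ be the value of $N$ at $\tau=k$. The left-hand side of \eqref{ss} is comparable to $N(\tau)$, and its derivative is $-N(\tau)$. Hence $N_{k+j}\lesssim e^{-cj}N_k$ for $j\geq0$. Since $|\ddot x|\lesssim N^3$, the velocity $\dot x$ has a limit as $\tau\to\infty$. After a Galilean boost this limit is zero, and $|\dot x|\lesssim N$.

\step2 \emph{Regularity.}

Fix $h\in\R^d\setminus\{0\}$. Apply Proposition \ref{long} with $\gamma=x$, $L=1/|h|$ and $J=[\inf J_k,t_0]$, and let $t_0\to\sup I$. By \eqref{diff} and \eqref{ss}, the function $\tilde v$ of \eqref{accel} satisfies $\|\tilde v^h-\tilde v\|_{L^p(J_k)}^p\lesssim|h|N_k$. Also, $|(e^{i(\dot x\cdot h)A}-1)v|\lesssim(|h|N)^{1/2}|A^{1/2}v|$ and $\|A^{1/2}v\|_{L^p(J_k)}\lesssim1$. So $w=v^h-v$, now in the original variables, satisfies
\[
a_k:=\|\cN(v^h)-\cN(v)\|_{L^{p'}(J_k)}\lesssim\|w\|_{L^p(J_k)}\lesssim(|h|N_k)^{1/p}.
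\]
Thus $\Sigma_k=\sum_{j\geq k}a_j$ decays exponentially. By compactness $w(t)\to0$ in $\cE$ as $\tau\to\infty$. So $w$ equals its Duhamel integral from the end of $I$, and \eqref{strRS} gives
\begin{equation}\label{wk}
\|A^{1/2}w\|_{L^\infty(J_k;L^2)}+\|w\|_{L^p(J_k)}\lesssim\Sigma_k.
\end{equation}

We claim that for every $\eta>0$,
\begin{equation}\label{rec}
a_k\leq\eta\Sigma_k+C_\eta|h|N_k.
\end{equation}
By scaling we may assume $N_k=1$. Up to translations, $|v|^\alpha\mathbf 1_{J_k}$ lies in a compact subset of $L^{(d+2)/2}_{t,x}$. Approximating it by bounded functions with bounded support, we get for any $\eta'>0$
\[
a_k\leq\eta'\|w\|_{L^p(J_k)}+C_{\eta'}\sup_{\mathcal B}\|w\|_{L^2(J_k\times\mathcal B)},
\]
where $\mathcal B$ runs over the unit balls. We split $w$ in the last norm into three parts. By \eqref{wk}, the modes with $m>m_0$ contribute $O(m_0^{-1/2}\Sigma_k)$. By \eqref{locsm} and the Christ-Kiselev lemma, the part $P_{>L}$ of the other modes contributes at most $C(m_0)L^{-1/2}\Sigma_k$. The rest contributes $O(L|h|)$. Choosing $\eta'$, $m_0$ and $L$ in this order proves \eqref{rec}.

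Now \eqref{rec} reads $(1-\eta)\Sigma_k\leq\Sigma_{k+1}+C_\eta|h|N_k$. We take $\eta$ small compared with the exponential decay rates of $\Sigma_k$ and $N_k$, and iterate. This gives $\Sigma_k\lesssim|h|N_k$. Letting $h\to0$ in \eqref{wk}, we conclude that
\begin{equation}\label{H1}
\|\nabla v\|_{L^\infty(J_k;L^2)}+\|\nabla v\|_{L^p(J_k)}\lesssim N_k.
\end{equation}

\step3 \emph{Conservation of energy.}

Let $H(v)=\int\frac14|\nabla v|^2+\cG(v)\,dx$. For $\uv=P_{\leq L}v$ we have
\[
\frac d{dt}H(\uv)=\re\int\big\langle iA^{-1}\big(\tfrac12\Delta\uv-P_{\leq L}\cN(v)\big),\ \cN(\uv)-P_{\leq L}\cN(v)\big\rangle\,dx.
\]
By \eqref{H1} and the Sobolev embedding, $v\in L^{2(\alpha+1)}(J_k\times\R^d)$. So, as $L\to\infty$, the second factor tends to zero strongly in $L^2(J_k\times\R^d)$ and weakly in $L^{p'}(J_k;W^{1,p'})$. Meanwhile $\nabla\uv\to\nabla v$ strongly in $L^p$. Hence $H(v(t))$ is constant. By \eqref{H1} and the Gagliardo-Nirenberg inequality, $H(v(t))\lesssim N(t)^2\to0$. Thus $H(v)=0$ and $v=0$, a contradiction.
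\end{proof}

\begin{proof}[Proof of Theorems \ref{mainRS} and \ref{main}]
Theorem \ref{minimal}(1) and Proposition \ref{rigRS} give $M_c=\infty$, which is Theorem \ref{mainRS}. Theorem \ref{minimal}(2) and Proposition \ref{rigKG} then give $E_c=\infty$ for every $\alpha$ in \eqref{range}. The $L^r$ bound follows from Corollary \ref{control}, and scattering from Proposition \ref{cauchy}(2).
\end{proof}

\appendix
\section{Resonances}

Write $m(j)=\sqrt{1+j^2}$ for $j\in\mathbb Z$.

\begin{lemma}\label{six}
Let $j_1,\dots,j_6\in\mathbb Z$ and $\epsilon_1,\dots,\epsilon_6\in\{\pm1\}$. If $\sum\epsilon_ij_i=0$ and $\sum\epsilon_im(j_i)=0$, then the terms of the second sum cancel in pairs.
\end{lemma}

\begin{proof}
Write $m(j)=k\sqrt D$ with $k\in\mathbb N$ and $D$ squarefree, and call $D$ the class of $m(j)$. The numbers $\sqrt D$ are linearly independent over $\mathbb Q$, so the second relation holds within each class. The class $D=1$ contains only $m(0)$.

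For $D>1$, the pair $(|j|,k)$ solves the Pell equation $j^2-Dk^2=-1$. Its solutions are given by $|j|+m(j)=e^{(2l+1)a}$ with $l\geq0$, where $e^a$ corresponds to the smallest one. So the elements of the class are the numbers $\cosh((2l+1)a)$, and $\cosh a\geq\sqrt2$. The ratio of two consecutive elements is at least
\[
\frac{\cosh3a}{\cosh a}=4\cosh^2a-3\geq5,
\]
and it equals $5$ only for $m(1)=\sqrt2$ and $m(7)=5\sqrt2$.

Remove all cancelling pairs, and suppose that some terms remain. The largest is at most the sum of five or fewer strictly smaller elements of its class. This forces the relation to be $m(7)=5m(1)$. But then $|\sum\epsilon_ij_i|\geq7-5>0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{res}]
Let $v$ have finitely many modes, and expand the mean value of $(\re e^{-i\tau A}v)^6$ in $(\tau,y)$. By Lemma \ref{six}, only the terms in which the masses cancel in pairs survive. The eigenspaces have dimension at most two, so the mean value is $O((\sum_m|v_m|^2)^3)=O(|v|^6)$. The mean value of $\|\re e^{-i\tau A}v\|^2_{L^2(\T)}$ is $\frac12|v|^2$. Hence, for $2\leq q\leq6$, the mean $L^q$ norm of $\re e^{-i\tau A}v$ is comparable to $|v|$. As $p\leq6$, this gives $\cG(v)\sim|v|^p$. Since $\re\langle\cN(v),w\rangle$ is the mean value of $\int_\T F(\re e^{-i\tau A}v)\re e^{-i\tau A}w\,dy$, we also get the formula for $\cG'$, and \eqref{lip} by H\"older's inequality. The commutation with $e^{i\theta A}$ is the translation invariance of the mean.

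If $d\leq2$, then $p\in\{4,6\}$ and $\cG$ is a polynomial. A relation with four terms becomes one with six after adding a cancelling pair. So by Lemma \ref{six} each monomial of $\cG$ is invariant under $v\mapsto e^{i\theta A^{-1}}v$. Differentiating at $\theta=0$ gives $\im\langle\cN(v),A^{-1}v\rangle=0$.
\end{proof}

\begin{remark}\label{periods}
The length of the circle matters only in this appendix, which is used only when $\alpha=\frac4d$. For another length, the masses are $\sqrt{1+cj^2}$ with $c>0$. If $d\geq2$ then $p\leq4$, and only relations with four terms are needed. These are trivial for every $c$, by strict convexity and strict subadditivity of $j\mapsto\sqrt{1+cj^2}$. So Theorem \ref{main} holds for every length, except possibly when $(d,\alpha)=(1,4)$. In that case the proof applies to the length $2\pi$ and to all lengths outside a countable set, since the analytic functions $c\mapsto\sqrt{1+cj^2}$, $j\geq0$, are linearly independent.
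\end{remark}

\end{document}
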